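# On the Critical Hölder Exponent for Pathwise Uniqueness of Equations Driven by Fractional Brownian Motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $1/(2H)$ is the exact Hölder threshold for pathwise uniqueness of multidimensional, uniformly elliptic equations $dX_t=\sigma(X_t)dB_t$, where $B$ is a fractional Brownian motion with Hurst parameter $H\in(1/2,1)$. Uniqueness holds at this exponent. On the other hand, an explicit coefficient in the plane, which misses this regularity only by a power of the logarithm, admits no strong solution from any starting point. This proves two conjectures of Matsuda and Mayorcas.

## 1. Motivation and main result

A basic question about a stochastic differential equation is whether the noise determines the solution. We study it for
$$dX_t=\sigma(X_t)\,dB_t,\qquad X_0=x\in\mathbb R^d,\tag{1.1}$$
where $\sigma:\mathbb R^d\to\mathbb R^{d\times d'}$ is bounded and *uniformly elliptic*, that is, $\sigma\sigma^\top\ge cI$ for some $c>0$. When $B$ is a Brownian motion, Itô's theorem gives pathwise uniqueness for Lipschitz $\sigma$. In dimension one, Yamada and Watanabe [YW71] lowered the Hölder exponent to $1/2$, and Barlow [Bar82] showed that one cannot go further even under ellipticity.

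Now let $B$ be a fractional Brownian motion (fBM) with Hurst parameter $H\in(1/2,1)$. Young integration gives a meaning to (1.1) when $\sigma\in C^\gamma$ with $\gamma>1/H-1$, and weak solutions exist throughout this range. Deterministic arguments give uniqueness for $\gamma>1/H$ (cf. [Lyo94, Dav08]). Following Matsuda and Perkowski [MP24], Matsuda and Mayorcas [MM23] used the randomness of $B$ to prove pathwise uniqueness for elliptic $\sigma$ whenever $\gamma>1/(2H)$.

This leaves the range $1/H-1<\gamma\le 1/(2H)$. Two conjectures are made in [MM23, Remark 1.5]: that uniqueness can fail for $\gamma<1/(2H)$, and that it holds for $\gamma=1/(2H)$. The known counterexamples do not decide the first one. In those of Davie [Dav08], the coefficient and the driving path are tailored to each other. Those of Hess-Childs and Rowan [HR26] concern additive noise with a random, time-dependent drift. We prove both conjectures.

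**Theorem 1.1.** *Let $H\in(1/2,1)$ and $\beta:=1/(2H)$.*

*(i) There is a periodic, diagonal $\sigma:\mathbb R^2\to\mathbb R^{2\times2}$, with diagonal entries in $[1/2,3/2]$, and there are $C,p>0$, such that*
$$|\sigma(x)-\sigma(y)|\le C|x-y|^{\beta}\log^p\frac1{|x-y|}\qquad\text{for }0<|x-y|\le\tfrac12,\tag{1.2}$$
*and such that, for every $x\in\mathbb R^2$ and $T\in(0,1]$, equation (1.1) has no strong solution on $[0,T]$. In particular, pathwise uniqueness fails.*

*(ii) If $\sigma:\mathbb R^d\to\mathbb R^{d\times d'}$ is bounded, uniformly elliptic and $\beta$-Hölder continuous, then pathwise uniqueness holds for (1.1), and the solution is strong.*

Adding an identity block to the coefficient in (i), and fixing the extra components of the noise, extends the example to higher dimensions.

**Corollary 1.2.** *Let $d=d'\ge2$ and $1/H-1<\gamma\le1$. Pathwise uniqueness holds for all bounded, uniformly elliptic, $\gamma$-Hölder coefficients if and only if $\gamma\ge1/(2H)$.*

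*Remark 1.3.* The restriction on the dimension is necessary. If $d=d'=1$ and $F'=1/\sigma$, every Young solution satisfies $F(X_t)=F(x)+B_t$.

Our starting point is the work of Boedihardjo and Geng [BG24] on the tail of $\int\phi(B^1)dB^2$ for $H<1/2$. They condition on $B^1$ to make this integral Gaussian, and use a rapidly oscillating Cameron–Martin path to bound its conditional variance from below. For $\phi=\sin(\lambda\,\cdot)$, that variance is of order $\lambda^{2\beta-2}$. Hence the shear
$$dX^1=dB^1,\qquad dX^2=\big(1+\lambda^{-\gamma}\sin\lambda X^1\big)dB^2$$
converts a gap $\lambda^{-1}$ between the first coordinates of two solutions into a gap $\lambda^{\beta-\gamma}\lambda^{-1}$ between their second coordinates. When $\gamma<\beta$ this is an amplification, and a lacunary chain of such shears makes arbitrarily small gaps macroscopic. Alternating shears at separated scales are also the mechanism in [HR26]. Here they must be laid out in space, and the solution returns to them repeatedly.

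For part (ii) we combine Cameron–Martin conditioning with the dyadic arguments of stochastic sewing [Lê20, Ger23, MM23] and a logarithmic functional in the spirit of Crippa and De Lellis [CDL08].

**Organisation.** Section 2 fixes the notions of solution and collects the facts about fBM that we need. Section 3 contains the proof of Theorem 1.1. Section 4 lists some remaining questions.

## 2. Basic properties of fractional Brownian motion and Young equations

We let $B$ be indexed by $\mathbb R$, with $B_0=0$. A filtration $(\mathcal F_t)_{t\ge0}$ is *compatible* with $B$ if, for each $t$, the path $B|_{(-\infty,t]}$ is $\mathcal F_t$-measurable and $\mathcal F_t$ is conditionally independent of $B$ given this path. This holds when the Wiener process in the Mandelbrot–van Ness representation of $B$ is an $(\mathcal F_t)$-Wiener process. A setting with positive times only reduces to this one by sampling the negative times from their conditional law given $B|_{[0,\infty)}$. We write $\mathbb E_s=\mathbb E[\,\cdot\,|\mathcal F_s]$.

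**Definition 2.1.** A *weak solution* is a process adapted to a compatible filtration, whose paths are a.s. Hölder continuous of every order below $H$ and satisfy (1.1) in Young's sense. It is *strong* if $X|_{[0,t]}$ is a.s. a function of $B|_{(-\infty,t]}$ for every $t$. *Pathwise uniqueness* means that weak solutions with the same noise, filtration and starting point coincide.

Weak solutions exist when $\sigma$ is bounded and $\gamma$-Hölder with $\gamma>1/H-1$ (cf. [MP24, Appendix B] and [MM23, Section 1.1]). Two copies of a weak solution that are conditionally independent given $B$ are adapted to a common compatible filtration, and they coincide only if the solution is strong. So pathwise uniqueness forces every weak solution to be strong [YW71, Kur07]. It therefore suffices to prove the absence of strong solutions in (i), and uniqueness in (ii).

All time intervals $I,J$ below lie in $[0,1]$. For $I=[s,t]$ we write $y(I)=y_{s,t}=y_t-y_s$, and $I',I''$ for the left and right halves of $I$. The $\mu$-Hölder seminorm on $I$ is $[y]_{\mu;I}$. We fix $\alpha\in(1/2,H)$ and $\gamma_0<\beta$ with $\alpha(1+\gamma_0)>1$, and set
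$$\|y\|_I:=\sup_I|y|+|I|^\alpha[y]_{\alpha;I}.$$
For a random variable $U$ and a number $c$, the notation $U\lesssim c$ means that $\|U\|_{L^q}\le C_qc$ for every $q<\infty$, with $C_q$ independent of all intervals and scale indices. For example, $\|B_{s,\cdot}\|_{[s,t]}\lesssim|t-s|^H$.

Young's inequality states that, for $\mu+\mu'>1$,
$$\Big|\int_Iy\,dz-y_{\min I}\,z(I)\Big|\le C[y]_{\mu;I}[z]_{\mu';I}|I|^{\mu+\mu'}.\tag{2.1}$$
Let $\sigma$ be bounded and $\gamma_0$-Hölder, and let $X$ be a solution. With $\xi=|I|^\alpha[X]_{\alpha;I}$ and $b=|I|^\alpha[B]_{\alpha;I}$, inequality (2.1) gives $\xi\le Cb(1+\xi^{\gamma_0})$. Thus
$$|I|^\alpha[X]_{\alpha;I}\le C\big(b+b^{1/(1-\gamma_0)}\big)\lesssim|I|^H.\tag{2.2}$$

We use Burkholder's inequality in the following form. If $I$ ranges over $L$ non-overlapping intervals, $\zeta_I$ is $\mathcal F_{\max I}$-measurable, $\zeta_I\lesssim c$ and $\mathbb E_{\min I}\zeta_I\lesssim c'$, then
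$$\sum_I\zeta_I\lesssim L^{1/2}c+Lc'.\tag{2.3}$$

By the spectral representation of fBM, a function $h$ with $h(0)=0$ and $h'\in C_c^\infty$ belongs to the Cameron–Martin space $\bar{\mathcal H}$, and
$$\|h\|_{\bar{\mathcal H}}^2=c_H\int_{\mathbb R}|\widehat{h'}(\omega)|^2|\omega|^{2H-1}d\omega.\tag{2.4}$$

**Lemma 2.2.** *Suppose that such an $h\neq0$ vanishes on $(-\infty,s]$, where $s\ge0$. Then*
$$B=\tilde B+\mathcal Nh/\|h\|_{\bar{\mathcal H}},$$
*where $\mathcal N$ is a standard Gaussian vector independent of $\mathcal F_s\vee\sigma(\tilde B)$.*

*Proof.* Let $\mathcal N^j$ be the Paley–Wiener integral against $B^j$ with $\mathbb E[\mathcal N^jB^j_t]=h(t)/\|h\|_{\bar{\mathcal H}}$. Then $\tilde B$ is uncorrelated with $\mathcal N$, hence independent of it. Since $\tilde B=B$ up to time $s$, compatibility shows that $\mathbb P(E|B)$ is a function of $\tilde B$ for every $E\in\mathcal F_s$. ∎

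We often take $h=\eta((\cdot-s)/u)$, where $\eta$ is a fixed smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. We call this the *step on $[s,s+u]$*. In this case $B_t=\tilde B_t+c_0u^H\mathcal N$ for $t\ge s+u$, with a constant $c_0>0$.

In particular, let $y$ be $\mathcal F_s$-measurable, and let $\mathsf m$ be the maximum or minimum of $B^i$ over a deterministic compact interval in $[s+u,\infty)$, possibly a point. Conditioning on $\mathcal F_s\vee\sigma(\tilde B)$ gives
$$\mathbb P\big(\operatorname{dist}(y+\lambda\mathsf m,\pi\mathbb Z)\le\varepsilon\big)\le C\varepsilon\,(1+\lambda^{-1}u^{-H})\qquad(\lambda,\varepsilon>0).\tag{2.5}$$

## 3. Proof of Theorem 1.1

The argument has three steps.

*Step one.* We show that line integrals at frequency $\lambda$ have size $\lambda^{\beta-1}$. The upper estimate comes with a decorrelation property, and the lower estimate survives conditioning.

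*Step two.* We place alternating shears on thin strips that accumulate at a line. Two solutions leaving this line separate by a fixed amount, however close they were before. This excludes strong solutions.

*Step three.* At the critical exponent, we show that $n$ scales together change the logarithm of the distance between two solutions by $O(n)$, uniformly in a Hölder norm. This forces uniqueness.

### 3.1 Two estimates on oscillatory line integrals

#### 3.1.1 The upper estimate

Let $\mathcal K_\kappa$ be the set of $d\times d'$ matrices $a$ with $\kappa^2I\le aa^\top\le\kappa^{-2}I$. An *elliptic process* is a process $Z=x+\int_0^\cdot a\,dB$, where $a$ is adapted, takes values in $\mathcal K_\kappa$, and satisfies $|I|^{\alpha\beta}[a]_{\alpha\beta;I}\lesssim|I|^{1/2}$. Its version frozen at time $r$ is $Z^{[r]}_v:=Z_r+a_rB_{r,v}$. By (2.1),
$$\|Z-Z^{[r]}\|_{[r,r+u]}\lesssim u^{H+1/2}.\tag{3.1}$$

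Put $\tau_k=2^{-k}$. The *spectrum* of a bounded function is the support of its Fourier transform. A *wave of order $k\ge0$* is a function $f:\mathbb R^d\to\mathbb R^{1\times d'}$ with $\|f\|_\infty\le C\tau_k^{1/2-H}$, whose spectrum lies in $\{|\omega|\le2\tau_k^{-H}\}$ and, if $k\ge1$, also in $\{|\omega|\ge\tau_k^{-H}/2\}$. By Bernstein's inequality, each derivative of $f$ costs a factor $C\tau_k^{-H}$.

**Proposition 3.1.** *Let $Z$ be an elliptic process and $f$ a wave of order $k$. For $I=[s,t]$ put $A(I)=\int_If(Z)dB$.*

*(a) One has $A(I)\lesssim|I|^{1/2}\min\{1,(|I|/\tau_k)^{H-1/2}\}$.*

*(b) Let $k\ge1$. Let $\psi$ be a random continuous function on $\mathbb R^{d'}$, measurable with respect to $\mathcal F_s\vee\sigma(B_{t,v}:v\ge t)$, with spectrum in $\{|\omega|\le\kappa\tau_k^{-H}/8\}$ and $\|\psi\|_\infty\lesssim\rho$. Then*
$$\mathbb E_s\big[\psi(B_{s,t})A(I)\big]\lesssim\rho\,(\tau_k^{1/2}+|I|).$$

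*Proof.* Write $\tau=\tau_k$. If $|J|\le\tau$ and $J\subset[r,r+u]$, then (2.1), (3.1) and Bernstein's inequality give
$$|A(J)|+\sup_z\Big|\int_Jf(z+Z^{[r]})dB\Big|\lesssim\tau^{1/2-H}|J|^H,\tag{3.2}$$
$$A(J)-\int_Jf(Z^{[r]})dB\lesssim\tau^{1/2-2H}u^{H+1/2}|J|^H.\tag{3.3}$$

We prove (b) first, with $\rho=1$ and $\Psi=\psi(B_{s,t})$. Cut $I$ into blocks $J=[b,b+\tau]\cap I$, where $b=s+i\tau$. The block $i=0$ contributes $\lesssim\tau^{1/2}$. For $i\ge1$ and $1\le m\le i$, put $\zeta_m=\int_Jf(Z^{[b-m\tau]})dB$. By (3.3), $A(J)-\zeta_1\lesssim\tau$. We claim that, with $r=b-m\tau$ and $m\le m'\le\min(2m,i)$,
$$\mathbb E_r[\Psi\zeta_m]\lesssim m^{-2}\tau^{1/2},\qquad\mathbb E_r[\Psi(\zeta_m-\zeta_{m'})]\lesssim m^{-1}\tau.\tag{3.4}$$
Telescoping along $m=1,2,4,\dots,i$ then gives $\mathbb E_s[\Psi A(J)]\lesssim\tau+i^{-2}\tau^{1/2}$. Summing over $i$ proves (b).

To prove (3.4), apply Lemma 2.2 to the step on $[r,b]$, and set $\mathcal G=\mathcal F_r\vee\sigma(\tilde B)$. Both $\psi$ and the increments of $B$ on $J$ are $\mathcal G$-measurable. For $z\in\mathbb R^d$ and $a\in\mathcal K_{\kappa/2}$, define
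$$\phi_{z,a}(y)=\psi(\tilde B_{s,t}+y)\int_Jf\big(z+a(\tilde B_{r,v}+y)\big)dB_v,\qquad\Phi(z,a)=\mathbb E\big[\phi_{z,a}\big(c_0(m\tau)^H\mathcal N\big)\big|\mathcal G\big].$$
Since $|a^\top\omega|\ge\kappa|\omega|/2$, the spectrum of $\phi_{z,a}$ lies in $\{|\omega|\ge\kappa\tau^{-H}/8\}$.

If a bounded function $\phi$ has spectrum in $\{|\omega|\ge R\}$, then for every $L$,
$$|\mathbb E\phi(\mathcal N)|+|\mathbb E[\mathcal N\phi(\mathcal N)]|\le C_LR^{-L}\|\phi\|_\infty.$$
Indeed, the high-frequency part of a Schwartz function has $L^1$ norm $O(R^{-L})$. We use this with $R=cm^H$.

Differentiating $\phi_{z,a}$ in $z$ replaces $f$ by $\nabla f$. Differentiating in $a$ produces, in addition, the factor $\tilde B_{r,v}+y$, and $\|\tilde B_{r,\cdot}\|_J\lesssim(m\tau)^H$. Bounding the integrals as in (3.2), we obtain
$$\sup_{z,a}\big(|\Phi|+\tau^H|\partial_z\Phi|+|\partial_a\Phi|\big)\lesssim m^{-3}\tau^{1/2}.\tag{3.5}$$
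This also bounds the Lipschitz constant of $\Phi$ in $a\in\mathcal K_\kappa$. If $|a-a'|\le\kappa/2$, the segment from $a$ to $a'$ stays in $\mathcal K_{\kappa/2}$, and otherwise one uses the bound on $|\Phi|$.

With $r'=b-m'\tau$, we have
$$\mathbb E[\Psi\zeta_m|\mathcal G]=\Phi(Z_r,a_r),\qquad\mathbb E[\Psi\zeta_{m'}|\mathcal G]=\Phi(Z^{[r']}_r,a_{r'}).$$
Moreover $Z_r-Z_r^{[r']}\lesssim(m\tau)^{H+1/2}$ and $a_r-a_{r'}\lesssim(m\tau)^{1/2}$. So (3.4) follows from (3.5).

For $|I|\le\tau$, part (a) is (3.2). Otherwise bisect $I$ repeatedly until the pieces $J$ have length in $(\tau/2,\tau]$. With $\bar A(J)=\mathbb E_{\min J}A(J)$,
$$A(I)=\bar A(I)+\sum_J\big(A(J)-\bar A(J)\big)+\sum_Q\big(\bar A(Q')+\bar A(Q'')-\bar A(Q)\big),$$
where $Q$ runs over the intervals that were bisected. The first sum consists of martingale differences, and so does the part of the second sum with $|Q|=u$. By (3.2), (2.3) and (b) with $\psi=1$, these are $\lesssim|I|^{1/2}$ and $\lesssim(|I|/u)^{1/2}(\tau^{1/2}+u)$ respectively, while $\bar A(I)\lesssim|I|^{1/2}$. Summing over the dyadic lengths $u\in(\tau,|I|]$ proves (a). ∎

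#### 3.1.2 The lower estimate: a resonant Cameron–Martin path

**Proposition 3.2.** *Let $d'=2$ and $\{i,j\}=\{1,2\}$. Let $J\subset[s+|J|,1]$ and $\lambda|J|^H\ge1$. Suppose that $\theta$ is $\mathcal F_s$-measurable, and that $\Upsilon$ is measurable with respect to $\mathcal F_s$ and the values of $B$ outside the interior of $J$. Then, for $0<\varepsilon<1$,*
$$\mathbb P\Big(\Big|\Upsilon+\int_J\cos(\lambda B^i+\theta)dB^j\Big|\le\varepsilon^9\lambda^{\beta-1}|J|^{1/2}\Big)\le C_H\,\varepsilon.$$

*Proof.* Define $w\le|J|$ by $\lambda w^H=\varepsilon^4$. Put $L=\lfloor|J|/w\rfloor$ and $t_l=\min J+lw$ for $0\le l<L$. Fix a nonzero $\varphi\in C_c^\infty(0,1)$, and let $\varphi_l=\varphi((\cdot-t_l)/w)$.

The process $b_v=w^{-H}B^i_{t_l,t_l+wv}$ is an fBM. With $\theta_l=\lambda B^i_{t_l}+\theta$, Taylor's formula gives
$$m_l:=\int\cos(\lambda B^i+\theta)\,d\varphi_l=-\varepsilon^4\sin\theta_l\int_0^1b\,\varphi'\,dv+O\Big(\varepsilon^8\int_0^1b^2dv\Big).$$
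The variable $\int b\varphi'$ is a nondegenerate Gaussian, and $\mathbb P(|\sin\theta_l|\le\varepsilon)\le C\varepsilon$ by (2.5). Hence $\mathbb P(|m_l|<\varepsilon^6/2)\le C\varepsilon$. Markov's inequality, applied to the number of such $l$, shows that
$$\sum_l|m_l|\ge L\varepsilon^6/4\tag{3.6}$$
outside an event of probability $C\varepsilon$.

Fix signs $e_l=\pm1$ and let $h=\sum_le_l\varphi_l$. From (2.4) and $|\omega|^{2H+1}\le w^{-2H-1}(1+w^4\omega^4)$,
$$\|h\|^2_{\bar{\mathcal H}}\le Cw^{-2H-1}\big(\|h\|_{L^2}^2+w^4\|h''\|_{L^2}^2\big)\le CLw^{-2H}.$$

Apply Lemma 2.2 to $h$, and condition on $\mathcal F_s$, $B^i$ and $\tilde B^j$. This fixes $\Upsilon$ and all the $m_l$, and leaves $\mathcal N^j$ standard Gaussian. Consider the event that (3.6) holds and $\operatorname{sgn}m_l=e_l$ for all $l$, where $\operatorname{sgn}0=1$. On it, the variable in the statement is conditionally Gaussian with standard deviation
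$$\frac{\sum_l|m_l|}{\|h\|_{\bar{\mathcal H}}}\ge c\,\varepsilon^6|J|^{1/2}w^{H-1/2}=c\,\varepsilon^6|J|^{1/2}(\varepsilon^4/\lambda)^{1-\beta}\ge c\,\varepsilon^8\lambda^{\beta-1}|J|^{1/2}.$$
The conditional probability in question is therefore at most $C\varepsilon$. These events are disjoint for different choices of signs, and summing over them completes the proof. ∎

### 3.2 An equation without strong solutions

#### 3.2.1 The coefficient

Set
$$K=300,\qquad\lambda_n=(n!)^{3K},\qquad\delta_n=n^{-4K}/\lambda_n.$$
Let $(i_n,j_n)$ be $(1,2)$ for even $n$ and $(2,1)$ for odd $n$. We introduce strips and pairwise disjoint neighbourhoods of them:
$$S_n=\{x:x^1\in[\tfrac1n,\tfrac1n+n^{-10}]+2\pi\mathbb Z\},\qquad O_n=\{x:\operatorname{dist}(x^1,\tfrac1n+2\pi\mathbb Z)<\tfrac1{4n^2}\}.$$

Choose smooth functions $\chi_{-2},\dots,\chi_2$ with disjoint supports in $(0,1)$, each equal to $1$ on some interval, its *plateau*. Let $\chi_{n,\nu}$ be the $2\pi$-periodisation of $\chi_\nu(n^{10}(\cdot-1/n))$. Define
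$$v_n(x)=\frac1{\lambda_n}\sum_{\nu=-2}^2\lambda_{n+\nu}^{1-\beta}\,\chi_{n,\nu}(x^1)\sin(\lambda_{n+\nu}x^{i_n}),\qquad\sigma_{jj}=1+\sum_{n\ge n_0:\ j_n=j}v_n,$$
and $\sigma_{12}=\sigma_{21}=0$. Thus $v_n$ is supported in $S_n$ and moves coordinate $j_n$ according to the phase of coordinate $i_n$. Its five frequencies allow it to respond to a range of gaps.

With $p=12K$ we have
$$\|v_n\|_\infty\le Cn^p\lambda_n^{-\beta},\qquad\|\nabla v_n\|_\infty\le Cn^p\lambda_n^{1-\beta}.$$
So the series converges in $C^{\gamma_0}$, and $\sigma_{jj}\in[1/2,3/2]$ once $n_0$ is large. The supports are disjoint and $n\le\log\lambda_n$. Therefore
$$|\sigma(x)-\sigma(y)|\le C\sup_{\lambda\ge2}\ (\log\lambda)^p\lambda^{-\beta}\min(1,\lambda|x-y|),$$
which gives (1.2).

The main estimate concerns two solutions driven by the same noise.

**Proposition 3.3.** *Fix $T\in(0,1]$. There are numbers $\varepsilon_m\to0$ with the following property for all large $m$ and all $N>m$. Let $X,X'$ be adapted solutions on $[s_1,T]$, and put $\Delta=X'-X$. Consider the event that*

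- *$X^1_{s_1},X'^1_{s_1}\in(-1,0)$ and $\Delta_{s_1}=\lambda_N^{-1}(1,1)$;*
- *after $s_1$, the process $X^1$ reaches $1$ before time $T/2$ and before reaching $-1$.*

*On this event, outside a set of probability $\varepsilon_m$, one has $\sup_{[s_1,T]}|\Delta|\ge\delta_m$.*

#### 3.2.2 The effect of one strip

Choose $\alpha'\in(1-\alpha,1/2)$ and $\alpha''\in(1-\alpha',\alpha)$, and put
$$M^{n,\nu}_t=\lambda_{n+\nu}^{1-\beta}\int_0^t\exp(\mathrm i\lambda_{n+\nu}B^{i_n})\,dB^{j_n}.$$
Its real and imaginary parts are integrals of waves along $Z=B$. By Proposition 3.1(a) and Kolmogorov's criterion, $[M^{n,\nu}]_{\alpha';[0,1]}\lesssim1$. Hence the events
$$\Omega_m=\big\{[B]_{\alpha;[0,1]}\le\log m,\ \ [M^{n,\nu}]_{\alpha';[0,1]}\le n\ \text{ for all }n\ge m,\ |\nu|\le2\big\}$$
have probability tending to one.

From now on $m$ is large and $n\ge m$. On $\Omega_m$, every solution has $\alpha$-Hölder seminorm at most $(\log n)^C$, by (2.2). Since $\alpha>1/2$, both $B$ and any solution oscillate by $o(n^{-2})$ in time $3n^{-4}$, and by $o(n^{-10})$ in time $n^{-20}$.

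**Lemma 3.4.** *On $\Omega_m$, if a solution $X$ stays in $O_n$ during $[s,t]$, then $X^{i_n}-B^{i_n}$ is constant there and*
$$\Big|\int_s^t\big(v_n(X_r)-v_n(X_s+B_{s,r})\big)dB_r^{j_n}\Big|\le\delta_n/2.\tag{3.7}$$
*Moreover, for every solution and all $s<t$,*
$$\Big|\int_s^tv_n(X)\,dB^{j_n}\Big|\le n^{16}/\lambda_n.\tag{3.8}$$

*Proof.* The first assertion holds because $\sigma_{i_ni_n}=1$ on $O_n$. If $c$ denotes the constant, then
$$\int_s^tv_n(X)dB^{j_n}=\frac1{\lambda_n}\sum_\nu\operatorname{Im}\Big(e^{\mathrm i\lambda_{n+\nu}c}\int_s^t\chi_{n,\nu}(X^1)\,dM^{n,\nu}\Big).\tag{3.9}$$
By (2.1) this is at most $n^{12}/\lambda_n$ in absolute value, and the same holds on subintervals.

It follows that $\chi_{n,\nu}(X^1_r)-\chi_{n,\nu}(X^1_s+B^1_{s,r})$ is bounded by $Cn^{22}/\lambda_n$. Its $\alpha$-Hölder seminorm is at most $n^{11}$. By interpolation, its $\alpha''$-Hölder norm decays faster than any power of $n$. Formula (3.9) also holds for the path $X_s+B_{s,\cdot}$, with the same $c$. So (2.1) gives (3.7).

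For (3.8), cut $[s,t]$ along the grid $n^{-4}\mathbb Z$. On each of the at most $n^4$ pieces, either $X$ avoids $S_n$ or it stays in $O_n$. ∎

Let $\lceil r\rceil_n$ be the first point of $n^{-4}\mathbb Z$ that is at least $r$. We say that $S_n$ is *touched* at time $r$ if it contains $X_r$ or $X'_r$.

**Lemma 3.5.** *There is an event $E_n$ with $\mathbb P(E_n)\le Cn^{-2}$, where $C$ does not depend on $X,X'$, such that the following holds on $\Omega_m\setminus E_n$. If $S_n$ is touched at a time $r\in[s_1+2n^{-4},T-n^{-4}]$ with*
$$|\Delta_r|\le1/\lambda_{n-2},\qquad|\Delta_r^{i_n}|\ge1/\lambda_{n+3},$$
*then $|\Delta^{j_n}_{\lceil r\rceil_n}|\ge2\delta_n$.*

*Proof.* Write $(i,j)=(i_n,j_n)$. For every grid interval $[s,t]\subset[s_1,T]$ of length $2n^{-4}$, put $Y_v=X^1_s+B^1_{s,v}$. Let $E_n'$ be the event that, for one of these intervals, the maximum or minimum of $Y$ over its right half is within $2n^{-10}$ of $1/n+2\pi\mathbb Z$. By (2.5),
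$$\mathbb P(E'_n)\le Cn^4\cdot n^{-10}\cdot n^{4H}\le Cn^{-2}.$$

Next, let $J$ be a cell of the grid $n^{-20}\mathbb Z$ in the right half of such an interval $[s,t]$. Let $|\nu|\le2$ and $\lambda=\lambda_{n+\nu}$. Define
$$\Gamma=2\lambda_n^{-1}\lambda^{1-\beta}\sin(\lambda\Delta^i_s/2),\qquad\theta=\lambda(X^i_s-B^i_s+\Delta^i_s/2),$$
$$\Upsilon=\Delta^j_s+\int_{[s,t]\setminus J}\big(v_n(X'_s+B_{s,v})-v_n(X_s+B_{s,v})\big)dB^j_v.$$
Let $E''_n$ be the event that, for some pair $(J,\nu)$, one has $\Gamma\ne0$ and
$$\Big|\Upsilon+\Gamma\int_J\cos(\lambda B^i+\theta)dB^j\Big|\le|\Gamma|\,n^{-208}\lambda^{\beta-1}.\tag{3.10}$$
There are at most $5n^{20}$ pairs. Proposition 3.2, applied to $\Upsilon/\Gamma$ with $\varepsilon=n^{-22}$, gives $\mathbb P(E''_n)\le Cn^{-2}$. Set $E_n=E'_n\cup E''_n$.

Now let $r$ be as in the statement, $t=\lceil r\rceil_n$ and $s=t-2n^{-4}$. Both solutions stay in $O_n$ during $[s,t]$. By Lemma 3.4, $\Delta^i$ is constant on this interval, and both $\Delta$ and $X^1-Y$ are $o(n^{-10})$ there. Choose $\nu$ so that
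$$1/\lambda_{n+\nu+1}\le|\Delta^i_s|\le1/\lambda_{n+\nu}.$$
Then $|\Gamma|\ge cn^{-3K}\lambda_n^{-1}\lambda^{1-\beta}$.

The value $Y_r$ is within $2n^{-10}$ of $1/n+2\pi\mathbb Z$, while the extrema of $Y$ over the right half are not. So $Y$ crosses the whole strip during that half. Let $J$ be a cell in that half in which $Y$ passes the centre of the plateau of $\chi_{n,\nu}$. Both $Y$ and $Y+\Delta^1_s$ stay in the plateau during $J$, and hence
$$v_n(X'_s+B_{s,v})-v_n(X_s+B_{s,v})=\Gamma\cos(\lambda B^i_v+\theta)\qquad(v\in J).$$
By (3.7), the expression inside the absolute value in (3.10) differs from $\Delta^j_t$ by at most $\delta_n$. Since (3.10) fails,
$$|\Delta_t^j|\ge cn^{-3K-208}/\lambda_n-\delta_n\ge2\delta_n.\qquad∎$$

#### 3.2.3 The core step: passing the gap from strip to strip

*Proof of Proposition 3.3.* We work on the event in the statement, intersected with $\Omega_m\setminus\bigcup_{n\ge m}E_n$. The discarded set has probability at most $\varepsilon_m:=\mathbb P(\Omega_m^c)+C/m$. We have
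$$\Delta^j_t=\Delta^j_{s_1}+\sum_{n:\,j_n=j}\int_{s_1}^t\big(v_n(X')-v_n(X)\big)dB^j.\tag{3.11}$$

Let $T_n$ be the first time after $s_1$ at which a strip of index at most $n$ is touched. Then $T_m\le T/2$, and $X^1\in(-1,1/m]$ on $[s_1,T_m]$. By (3.8), for $m\le n<N$ and $t\le T_n$,
$$|\Delta_t|\le\frac{\sqrt2}{\lambda_N}+2\sum_{l>n}\frac{l^{16}}{\lambda_l}\le\frac1{\lambda_n}.\tag{3.12}$$

Call $(n,r)$ *admissible* if $m\le n\le N$, $r\le\min(T_m,T_{n-2})$, and $S_n$ is touched at time $r$. For such a pair, $|\Delta_r|\le1/\lambda_{n-2}$ by (3.12). Thus both solutions lie in $O_n$ at all times within $2n^{-4}$ of $r$. In particular $r\ge s_1+2n^{-4}$. We claim that
$$|\Delta^{j_n}_{\lceil r\rceil_n}|\ge2\delta_n\qquad\text{for every admissible }(n,r).\tag{3.13}$$

We use induction on $\lceil r\rceil_n$, which takes finitely many values. Since $\delta_{n+1}\ge1/\lambda_{n+3}$, Lemma 3.5 reduces (3.13) to the inequality $|\Delta^{i_n}_r|\ge\delta_{n+1}$. Up to time $r$, only the indices $n-1,n+1,n+3,\dots$ contribute to this coordinate in (3.11). There are three cases.

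1. *$S_{n-1}$ was touched before $r$.* Then $n-1>m$. Put $n'=n-1$.
2. *$S_{n-1}$ was not touched before $r$, and $n<N$.* Then $r\le T_{n-1}$, and $X$ has crossed $S_{n+1}$ on its way to $O_n$. Put $n'=n+1$.
3. *$S_{n-1}$ was not touched before $r$, and $n=N$.* Then $|\Delta_r^{i_N}|\ge\lambda_N^{-1}-2\sum_{l>N}l^{16}/\lambda_l\ge\delta_{N+1}$, as required.

In the first two cases, let $r'$ be the last time before $r$ at which $S_{n'}$ is touched, and put $t'=\lceil r'\rceil_{n'}$. The pair $(n',r')$ is admissible. Both solutions are in $O_{n'}$ during $[r',t']$, so $t'<r$. As $j_{n'}=i_n$, the induction hypothesis gives $|\Delta^{i_n}_{t'}|\ge2\delta_{n'}$. During $[t',r]$, only indices $l\ge n'+2$ contribute to this coordinate. Hence
$$|\Delta^{i_n}_r|\ge2\delta_{n'}-2\sum_{l\ge n'+2}l^{16}/\lambda_l\ge\delta_{n'}\ge\delta_{n+1}.$$
This proves (3.13).

Finally, (3.12) and $X^1_{T_m}\in(-1,1/m]$ show that the strip touched at time $T_m$ is $S_m$. So $(m,T_m)$ is admissible, and (3.13) gives the result. ∎

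*Proof of Theorem 1.1(i).* Suppose that $X=F(B)$ is a strong solution on $[0,T]$.

We first show that $X^1_{T/2}>x^1+4\pi$ with positive probability. If driving paths converge in $\alpha$-Hölder norm to $t\mapsto(20\pi t/T,0)$, then by (2.1) and (2.2) any corresponding solutions have a subsequence converging to a solution of the limit equation. That solution satisfies $\dot X^1\ge10\pi/T$. So the inequality holds for all driving paths in some neighbourhood of this line, and such a neighbourhood has positive Gaussian measure.

On this event, $X^1$ crosses an interval $[2\pi k-1,2\pi k+1]$ upwards. Choose rational times $s_0<s_1$ just after the last visit to $2\pi k-1$ preceding the end of the crossing. By countability, there are deterministic $k,s_0,s_1$ and $c>0$ for which the following event $\mathcal A$ has positive probability. By periodicity we take $k=0$.

> $X^1\in[-1+c,-c]$ during $[s_0,s_1]$, and afterwards $X^1$ reaches $1$ before time $T/2$ and before reaching $-1$.

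Let $h$ be the step on $[s_0,s_1]$, let $h_N=\lambda_N^{-1}(h,h)$, and put $X'=F(B+h_N)$. The laws of $B$ and $B+h_N$ are equivalent. Hence $X'$ is adapted, equals $X$ up to time $s_0$, and solves the equation driven by $B+h_N$. On $[s_1,T]$ it is therefore driven by $B$.

Since $\sigma=I$ on $\{-1<x^1<0\}$, on $\mathcal A$ we have $X'=X+h_N$ during $[s_0,s_1]$ when $N$ is large. Fix a large $m$ with $\varepsilon_m<\mathbb P(\mathcal A)/2$. Proposition 3.3 yields
$$\mathbb P\big(\|F(B+h_N)-F(B)\|_\infty\ge\delta_m\big)\ge\mathbb P(\mathcal A)/2\qquad\text{for all large }N.\tag{3.14}$$

On the other hand, $h_N\to0$ in the Cameron–Martin space, so the law of $B+h_N$ converges to that of $B$ in total variation. By Lusin's theorem, $F$ is uniformly continuous on compact sets of probability arbitrarily close to one. Thus $F(B+h_N)\to F(B)$ in probability, which contradicts (3.14). ∎

### 3.3 Uniqueness at the critical exponent

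Let $\sigma$ be as in Theorem 1.1(ii), and let $X,Y$ be weak solutions on $[0,T]$, $T\le1$, with the same noise, filtration and starting point.

#### 3.3.1 Reduction to a linear equation

Choose $\kappa,\delta>0$ so that the segment from $\sigma(y)$ to $\sigma(y')$ lies in $\mathcal K_\kappa$ whenever $|y-y'|\le\delta$. Let $T_*=T\wedge\inf\{t:|X_t-Y_t|\ge\delta\}$. For $\theta\in[0,1]$, define
$$Z^\theta_t=x+\int_0^t\big((1-\theta)\sigma(X_{v\wedge T_*})+\theta\sigma(Y_{v\wedge T_*})\big)dB_v,\qquad t\in[0,1].$$
By (2.2) these are elliptic processes, uniformly in $\theta$. Up to time $T_*$ we have $Z^\theta=(1-\theta)X+\theta Y$.

Take a Littlewood–Paley decomposition $\sigma=\sum_{k\ge0}\sigma_k$ at the frequencies $\tau_k^{-H}$. It converges in $C^{\gamma_0}$, and $\|\sigma_k\|_\infty\le C\tau_k^{H\beta}=C\tau_k^{1/2}$. So the rows of $\partial_i\sigma_k$ and of $\tau_k^{-H}\sigma_k$ are waves of order $k$.

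Fix $n\ge1$. Define matrix-valued paths $G_k$, acting on $(y,c)\in\mathbb R^d\times\mathbb R$, by
$$G_k(I)(y,c)=\begin{cases}\Big(\displaystyle\int_0^1\!\!\int_I(y\cdot\nabla)\sigma_k(Z^\theta)\,dB\,d\theta,\ 0\Big),&k\le n,\\[3mm]\Big(c\,\tau_k^{-H}\displaystyle\int_I\big(\sigma_k(Z^1)-\sigma_k(Z^0)\big)dB,\ 0\Big),&k>n.\end{cases}$$
Put $c_k=\min\{1,(\tau_k/\tau_n)^H\}$ and $G=\sum_kc_kG_k$. Then $\sum_kc_k\le Cn$, and $G$ is $\alpha$-Hölder continuous. Let $V$ be the solution of the linear Young equation
$$dV=dG\,V,\qquad V_0=(0,\tau_n^H).$$
Its last coordinate is constant, so $V$ never vanishes. By uniqueness for linear equations,
$$V_t=(Y_t-X_t,\ \tau_n^H)\qquad\text{for }t\le T_*.\tag{3.15}$$

**Proposition 3.6.** *Uniformly in $n$, one has $\log|V_t|-\log|V_s|\lesssim n|t-s|^{1/2}$.*

Treating each pair of scales separately would give $n^2$ in place of $n$, which is not enough. The gain comes from the decorrelation in Proposition 3.1(b).

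#### 3.3.2 Interaction between scales

Put $\epsilon=H-1/2\in(0,1/2)$ and
$$g_j=\sum_lc_l\,(1+|l-j|)\,2^{-\epsilon|l-j|},\qquad\text{so that}\qquad\sum_{j\ge0}g_j\le Cn.$$

**Lemma 3.7.** *Let $u\in(\tau_{j+1},\tau_j]$. If $|J|=u$, then*
$$G(J)\lesssim nu^{1/2},\qquad\mathbb E_{\min J}G(J)\lesssim u^{1/2}+nu.\tag{3.16}$$
*If $I=[s,s+2u]$, then*
$$\mathbb E_s[G(I')\otimes G(I'')]\lesssim g_ju+nu^{17/16}+n^2u^{3/2}.\tag{3.17}$$

*Proof.* Each entry of $G_k$ is an average, or a difference, of integrals covered by Proposition 3.1. Therefore
$$G_k(J)\lesssim u^{1/2}2^{-\epsilon(j-k)_+}\quad(k\ge0),\qquad\mathbb E_{\min J}G_k(J)\lesssim\tau_k^{1/2}+u\quad(k>j).\tag{3.18}$$
Summing with the weights $c_k$ gives (3.16).

For (3.17), let $t=s+u$. We must bound $\sum_{k,l}c_kc_lQ_{k,l}$, where
$$Q_{k,l}=\mathbb E_s[G_k(I')\otimes G_l(I'')]=\mathbb E_s[G_k(I')\otimes\mathbb E_tG_l(I'')].$$
Write $m=|l-j|$, and fix $k_0$ with $2^{k_0H}\ge16\kappa^{-2}$.

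*The terms with $l>9j/8$.* By (3.18), $Q_{k,l}\lesssim u^{1/2}(\tau_l^{1/2}+u)$. Their weighted sum is $\lesssim nu^{17/16}+n^2u^{3/2}$.

*The terms with $l\le9j/8$ and $k\le l+m+k_0$.* Here $u\le\tau_l^{1/2}$, so (3.18) gives $\mathbb E_tG_l(I'')\lesssim u^{1/2}2^{-\epsilon m}$. The sum of $|G_k(I')|$ over these $k$ is $\lesssim(1+m)u^{1/2}$. The weighted sum is thus $\lesssim g_ju$.

*The terms with $l\le9j/8$ and $k>l+m+k_0$.* Consider one of the integrals $\int_{I''}f(Z)dB$ that make up $G_l(I'')$. Its version frozen at time $s$ is $\psi(B_{s,t})$, where
$$\psi(y)=\int_{I''}f(Z_s+a_sy+a_sB_{t,v})\,dB_v.$$
The spectrum of $\psi$ lies in $\{|\omega|\le2\tau_l^{-H}/\kappa\}$. By the choice of $k_0$, Proposition 3.1(b) applies to $\psi$ and to waves of order $k$ on $I'$.

Cut $I''$ into $\lceil u/\tau_l\rceil$ equal pieces. Then (3.2) gives $\|\psi\|_\infty\lesssim\rho_l$, where
$$\rho_l=u^{1/2}2^{-\epsilon m}\ \text{ if }l\le j,\qquad\rho_l=u^{1/2}2^{m/2}\ \text{ if }l>j.$$
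Since $u/\tau_l\le u^{-1/8}$, estimate (3.3) shows that the error made by freezing is
$$\lesssim u\max\{1,(u/\tau_l)^{H+1/2}\}\le u^{3/4}.$$
Also $\rho_lu\le u^{5/4}$. Combining these bounds with (3.18) and Proposition 3.1(b),
$$Q_{k,l}\lesssim u^{5/4}+\rho_l\tau_k^{1/2}.$$
The first term has weighted sum at most $Cn(j+1)u^{5/4}\le Cnu^{17/16}$. For the second, note that $l+m$ equals $j$ if $l\le j$, and equals $j+2m$ otherwise. In both cases
$$\rho_l\sum_{k>l+m}\tau_k^{1/2}\le Cu\,2^{-\epsilon m},$$
so its weighted sum is at most $Cg_ju$. ∎

#### 3.3.3 Growth of the logarithm

*Proof of Proposition 3.6.* Refining Riemann sums dyadically gives, for any $\alpha$-Hölder path $y$,
$$\int_Jy\,dG=y_{\min J}\,G(J)+\sum_Iy(I')\,G(I''),\tag{3.19}$$
where $I$ runs, generation by generation, over $J$ and its dyadic subintervals.

We first apply this to $\mathbb G(J)=\int_JG_{\min J,v}\otimes dG_v$. By (2.3) and Lemma 3.7, the generation with $|I|=2u$ and $u\in(\tau_{j+1},\tau_j]$ contributes
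$$\lesssim|J|^{1/2}n^2u^{1/2}+|J|\,(g_j+nu^{1/16}+n^2u^{1/2}).\tag{3.20}$$
Summing over generations gives $\mathbb G(J)\lesssim n^2|J|$.

Let $\omega_J$ be the homogeneous $5/2$-variation norm of the rough path $(G,\mathbb G)$ on $J$. We have $G(I)\lesssim n|I|^{1/2}$ and $\mathbb G(I)\lesssim n^2|I|$ for all $I$. Kolmogorov's criterion for rough paths [FH20, Theorem 3.1], applied after rescaling $J$ to unit length, therefore yields $\omega_J\lesssim n|J|^{1/2}$.

The direction $U=V/|V|$ solves
$$dU=dG\,U-\langle U,dG\,U\rangle U,$$
an equation on the unit sphere with smooth vector fields that do not depend on $n$. Put $W=U\otimes U$. There is a bounded function $F$, with values in linear maps and independent of $n$, such that
$$|W(J)|\le C\omega_J\lesssim n|J|^{1/2},\qquad|W(J)-F(U_{\min J})G(J)|\le C\omega_J^2\lesssim n^2|J|.\tag{3.21}$$
For $\omega_J\le1$ this is the standard Euler estimate for rough differential equations (cf. [Dav08] and [FV10, Chapter 10]). For $\omega_J>1$ it holds because $W$ is bounded.

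Now $d\log|V|=W\cdot dG$. Divide $[s,t]$ into $L=\lceil n^2(t-s)\rceil$ equal intervals $J$, of length $u_0\le n^{-2}$, and use (3.19) on each. We claim that
$$\sum_JW_{\min J}\cdot G(J)\lesssim n|t-s|^{1/2}.$$
For $L=1$ this is (3.16). For $L>1$ we have $u_0\ge n^{-2}/2$, and (2.3) and (3.16) give the bound $n|t-s|^{1/2}+|t-s|(u_0^{-1/2}+n)$, which suffices.

It remains to treat the terms $\zeta_I=W(I')\cdot G(I'')$ with $|I|=2u\le n^{-2}$. They satisfy $\zeta_I\lesssim n^2u$. To estimate $\mathbb E_{\min I}\zeta_I$, write
$$W(I')=F(U_{\min I})G(I')+R_I.$$
The first part is covered by (3.17). The remainder $R_I$ is $\mathcal F_{\max I'}$-measurable. So by (3.21) and (3.16) it contributes $\lesssim n^2u\,(u^{1/2}+nu)\le2n^2u^{3/2}$.

By (2.3), each generation thus obeys the bound (3.20), with $|t-s|$ in place of $|J|$. This time only lengths $u\le n^{-2}$ occur, so that $\sum_un^2u^{1/2}\le Cn$. Since also $\sum_jg_j\le Cn$, the total is $\lesssim n|t-s|^{1/2}$. ∎

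*Proof of Theorem 1.1(ii).* Let $\Lambda^n_t=n^{-1}\log|V_t|$. By Proposition 3.6 and Kolmogorov's criterion,
$$\sup_n\mathbb E\,[\Lambda^n]_{1/4;[0,1]}<\infty.$$
By Fatou's lemma, almost surely these seminorms are bounded along a subsequence. On the other hand, (3.15) shows that for every $t\le T_*$,
$$\lim_{n\to\infty}\Lambda^n_t=-H\log2\cdot\mathbf 1_{\{X_t=Y_t\}}.$$
This indicator is therefore a continuous function of $t\in[0,T_*]$. It equals one at $t=0$, so $X=Y$ on $[0,T_*]$. Consequently $T_*=T$, and pathwise uniqueness follows. ∎

## 4. Further questions

The exponent $p$ in (1.2) comes from crude union bounds and has not been optimised. It would be interesting to find the exact class of moduli of continuity that guarantee uniqueness. The proof of part (ii) suggests an integral test of Osgood type.

The coefficient in part (i) is smooth away from a periodic family of lines, so solutions can only split after reaching one of them. One may ask whether a Weierstrass-type coefficient of exponent below $1/(2H)$, with all scales active everywhere, makes solutions split immediately and almost surely from every point.

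Finally, Lemma 3.7 relies on the decay $2^{-(H-1/2)|l-j|}$ between scales. Our argument therefore says nothing about the exponent $1/(2H)$ when $H<1/2$, where the integral in (1.1) also needs a different construction.
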